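# Pointed finite tensor categories over abelian groups and groups of odd order

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify, in characteristic zero, the pointed finite tensor categories whose group of invertible objects is abelian or has odd order. No grading is assumed and the associator is arbitrary. In particular, every finite-dimensional basic quasi-Hopf algebra over such a group is twist equivalent to its associated graded. The main step is a vanishing theorem for the third bialgebra cohomology of Nichols algebras, proved with the Weyl groupoid.

## 1. Introduction

The field $k$ is algebraically closed of characteristic $0$. A finite tensor category $\mathcal C$ is *pointed* if its simple objects are invertible. They then form a finite group $G$, and the semisimple objects form a tensor subcategory $\mathcal C_0=\mathrm{Vec}_G^\omega$ with simple objects $\delta_g$. Pointed finite tensor categories are exactly the representation categories of finite-dimensional basic quasi-Hopf algebras, and $|G|$ is the codimension of the radical.

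### Previous results

- Etingof and Gelaki [EG1] treated $|G|=2$, up to liftings. In [EG2] they completed the classification for $|G|$ prime.
- Angiono [An1] completed it for cyclic $G$ of order not divisible by $2,3,5,7$.
- Huang, Liu, Yang and Ye [HLYY] classified the *coradically graded* categories for all abelian $G$. See also Angiono–Galindo [AG]. Determining their liftings is posed as an open problem in [An2, Question 3.1].
- For pointed *Hopf* algebras, Angiono and García Iglesias [AGI] showed that all liftings over abelian groups are cocycle deformations. Andruskiewitsch, Heckenberger and Vendramin [AHV] treated groups of odd order. These results concern categories with a fiber functor.

### New results

An object $V$ of the center $\mathcal Z(\mathrm{Vec}_G^\omega)$ is a $G$-graded space with a projective action of $G$. Its support $\operatorname{supp}V\subseteq G$ is stable under conjugation. If its Nichols algebra $\mathfrak B(V)$ is finite-dimensional, let $\mathcal C(G,\omega,V)$ be the category of $\mathfrak B(V)$-modules in $\mathrm{Vec}_G^\omega$. This is the representation category of the bosonization of $\mathfrak B(V)$, a radically graded basic quasi-Hopf algebra of dimension $|G|\dim\mathfrak B(V)$.

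In a pointed braided fusion category, let $Q(a)$ be the self-braiding of a simple object $a$, and $b(a,a')$ the double braiding. The *Dynkin diagram* of $a_1\oplus\dots\oplus a_\theta$ has vertices labelled $Q(a_i)$, with an edge labelled $b(a_i,a_j)$ whenever $i\neq j$ and this scalar is not $1$. Call $V$ **admissible** if:

1. the subgroup $K=\langle\operatorname{supp}V\rangle$ is abelian;
2. $\mathcal Z(\mathrm{Vec}_K^\omega)$ is pointed;
3. the Dynkin diagram of $V$ in $\mathcal Z(\mathrm{Vec}_K^\omega)$ has no vertex labelled $1$, and each component with more than one vertex is in Heckenberger's list [H2].

**Theorem A.** *Let $\mathcal C$ be a pointed finite tensor category with $\mathcal C_0=\mathrm{Vec}_G^\omega$. Assume one of the following:*

- *$G$ is abelian;*
- *$G$ has odd order;*
- *the elements $g$ with $\operatorname{Ext}^1(\mathbf 1,\delta_g)\ne0$ commute pairwise.*

*Then $\mathcal C$ is tensor equivalent to $\mathcal C(G,\omega,V)$ for an admissible $V$. Every admissible $V$ occurs. Moreover, $\mathcal C(G,\omega,V)\simeq\mathcal C(G',\omega',V')$ if and only if some tensor equivalence $\mathrm{Vec}_G^\omega\to\mathrm{Vec}_{G'}^{\omega'}$ induces an equivalence of centers taking $V$ to $V'$.*

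The abelian case answers [An2, Question 3.1]. The odd case covers all pointed finite tensor categories of odd Frobenius–Perron dimension. Non-commuting supports in groups of even order are not treated here.

The proof rests on two further results.

**Theorem B.** *If $\operatorname{supp}V$ is commutative and $\dim\mathfrak B(V)<\infty$, then the third cohomology of the full Gerstenhaber–Schack complex of $\mathfrak B(V)$ in $\mathcal Z(\mathrm{Vec}_G^\omega)$ is zero.*

The complex is defined in Section 4. It controls the product, coproduct and associator together. Rigidity of the product and coproduct alone, for $G$ abelian and $\omega=1$, is due to Angiono, Kochetov and Mastnak [AKM]. The associator is studied in [AAM] under a cohomological vanishing hypothesis.

**Theorem C.** *If $|G|$ is odd, $V\in\mathcal Z(\mathrm{Vec}_G^\omega)$ and $\dim\mathfrak B(V)<\infty$, then $\operatorname{supp}V$ is commutative.*

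For $\omega=1$ this is proved in [AHV]. Section 7 gives consequences for quasi-Hopf algebras and for finite generation of cohomology.

## 2. Results used

A *pre-Nichols algebra* is a connected graded Hopf algebra generated in degree one.

Let $\Lambda=\mathbb Z^\theta$ with basis $\alpha_1,\dots,\alpha_\theta$, and let $q$ be a bicharacter on $\Lambda$. Put
$$q_{ij}=q(\alpha_i,\alpha_j),\qquad Q(\mu)=q(\mu,\mu),\qquad b(\mu,\nu)=q(\mu,\nu)q(\nu,\mu).$$
Let $\mathrm{Vec}_\Lambda^q$ be the category of $\Lambda$-graded spaces braided by $q$, with simple objects $k_\mu$. Let $\mathfrak B_q$ be the Nichols algebra of $\bigoplus_i k_{\alpha_i}$, with generators $x_i$. Write $(n)_t=1+t+\dots+t^{n-1}$ and $\mathbb N=\{0,1,2,\dots\}$.

**(F1)** [HLYY, §2 and Theorems 0.1, 0.2, 3.1]. Let $K$ be a finite abelian group. The category $\mathcal Z(\mathrm{Vec}_K^\omega)$ is pointed if $K$ is generated by two elements. It is also pointed if $K$ is generated by the support of an object with finite-dimensional Nichols algebra. Every finite-dimensional pre-Nichols algebra in $\mathcal Z(\mathrm{Vec}_K^\omega)$ is a Nichols algebra. (This is the dual form of Theorem 0.2.)

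**(F2)** [H1], [HS]. Let $\mathfrak B_q$ be finite-dimensional, over any field. For $i\ne j$ the number
$$m_{ij}=\min\{m\geq0:(m+1)_{q_{ii}}\,(1-q_{ii}^m\,b(\alpha_i,\alpha_j))=0\}$$
is finite. Define $s_i\alpha_i=-\alpha_i$ and $s_i\alpha_j=\alpha_j+m_{ij}\alpha_i$. The *reflection* $q'$ of $q$ at $i$ is given by $q'(s_i\mu,s_i\nu)=q(\mu,\nu)$. Then:

- $\mathfrak B_{q'}$ is finite-dimensional.
- Some composite of successive reflections maps $\mathbb N^\theta$ into $-\mathbb N^\theta$.
- If $\theta=2$, some iterated reflection of $q$ has $m_{12}m_{21}\le3$.
- Put $z_n=(\operatorname{ad}_cx_i)^nx_j$. Then $z_{m_{ij}+1}=0$, and the elements $z_nx_i^l$ with $n\le m_{ij}$ and $x_i^l\neq0$ are linearly independent.

**(F3)** [H2]. In characteristic $0$, suppose the labels of the Dynkin diagram are roots of unity. Then $\mathfrak B_q$ is finite-dimensional exactly when condition 3 above holds. In that case every cycle in the diagram contains a vertex labelled $-1$.

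**(F4)** [AKM, Proposition 6.2 and Theorem 6.3]. In characteristic $0$, let $\mathfrak B_q$ be finite-dimensional. Realize its generators as a Yetter–Drinfeld module $V$ over an abelian group, by elements $g_i$ and characters $\chi_j$ with $\chi_j(g_i)=q_{ij}$. Then the defining ideal has a set $\mathcal R$ of $\Lambda$-homogeneous generators with $\operatorname{Hom}_{\mathcal{YD}}(k\mathcal R,V)=0$.

**(F5)** [H3]. Let $\mathfrak B_q$ be finite-dimensional. Its double $U(q)$ has generators $E_i,F_i,K_i^{\pm1},L_i^{\pm1}$, of degrees $\alpha_i,-\alpha_i,0,0$, with
$$E_iF_j-F_jE_i=\delta_{ij}(K_i-L_i).$$
It has a triangular decomposition $U^-\otimes k[K_i^{\pm1},L_i^{\pm1}]\otimes U^+$, where $U^+\cong\mathfrak B_q$ and $U^-\cong\mathfrak B_q^{\rm op}$. For the reflection $q'$ at $i$ there is an algebra isomorphism $U(q)\to U(q')$ sending degree $\mu$ to degree $s_i\mu$, $K_\mu$ to $K_{s_i\mu}$, and $L_\mu$ to $L_{s_i\mu}$.

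**(F6)** [HV, Theorem 2.1]. Over any field, let $W_1,W_2$ be absolutely simple Yetter–Drinfeld modules over a non-abelian group generated by their supports. Suppose $c^2\ne\mathrm{id}$ on $W_1\otimes W_2$ and $\dim\mathfrak B(W_1\oplus W_2)<\infty$. Then, up to order, the supports have sizes $(2,2)$, $(3,1)$, $(3,2)$, $(4,1)$ or $(4,2)$.

## 3. Reconstruction inside the center

Let $\mathcal C$ be any pointed finite tensor category, and put $\mathcal V=\mathcal Z(\mathcal C_0)$. This is a semisimple braided category. We suppress the associativity constraints of $\mathcal C_0$ and $\mathcal V$.

A *quasi-bialgebra in $\mathcal V$* is an algebra $R$ with algebra morphisms $\Delta:R\to R\otimes R$ and $\varepsilon:R\to\mathbf 1$, and an invertible element $\Phi:\mathbf 1\to R^{\otimes3}$, satisfying Drinfeld's axioms. Here tensor powers of $R$ carry the braided tensor product multiplication.

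The half-braiding of $R$ lets $R^{\otimes n}$ act on a tensor product of $n$ $R$-modules in $\mathcal C_0$. So these modules form a monoidal category ${}_R\mathcal C_0$, with associator given by $\Phi$. Twisting by an invertible counital element $J:\mathbf 1\to R\otimes R$ gives an equivalent monoidal category.

**Proposition 3.1.** *There is a quasi-bialgebra $R$ in $\mathcal V$ with $\mathcal C\simeq{}_R\mathcal C_0$, such that $I=\ker\varepsilon$ is nilpotent. The algebra $\operatorname{gr}R=\bigoplus I^n/I^{n+1}$ is a pre-Nichols algebra of $V=I/I^2$. The isomorphism class of $V$ in $\mathcal V$ depends only on $\mathcal C$, and*
$$\operatorname{supp}V=\{g:\operatorname{Ext}^1(\mathbf 1,\delta_g)\neq0\}.$$

*Proof.* **Step 1: a half-braiding.** Let $e:P\to\mathbf 1$ be the projective cover. Let $\Sigma_g$ be the set of isomorphisms $\sigma:P\otimes\delta_g\to\delta_g\otimes P$ with $(\mathrm{id}\otimes e)\sigma=e\otimes\mathrm{id}$. It is nonempty, since both objects are projective covers of $\delta_g$.

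The operation $(\mathrm{id}\otimes\sigma')(\sigma\otimes\mathrm{id})$ makes $\bigsqcup_g\Sigma_g$ a group, because the choice of an isomorphism $\delta_g\otimes\delta_h\cong\delta_{gh}$ cancels. This group is an extension of $G$ by $\Sigma_1=1+\operatorname{rad}\operatorname{End}P$. The powers of the radical filter $\Sigma_1$ with quotients that are $k$-linear representations of $G$. These have no higher cohomology. So the extension splits, uniquely up to conjugation by $\Sigma_1$.

A splitting is a half-braiding $\sigma_Y:P\otimes Y\to Y\otimes P$, for $Y\in\mathcal C_0$, compatible with $e$.

**Step 2: a diagonal.** The morphism $(e\otimes\mathrm{id},\mathrm{id}\otimes e):P\otimes P\to P\times_{\mathbf 1}P$ is an epimorphism. Lifting the diagonal gives $d:P\to P\otimes P$ with
$$(e\otimes\mathrm{id})d=\mathrm{id}=(\mathrm{id}\otimes e)d.$$
If two objects carry half-braidings with $\mathcal C_0$, then $G$ acts on the morphisms between them by conjugation with the half-braidings. The invariants are the morphisms compatible with the half-braidings. By averaging, we may assume that $d$ is compatible.

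**Step 3: the algebra.** The functor $Y\mapsto P\otimes Y$ from $\mathcal C_0$ to $\mathcal C$ is a $\mathcal C_0$-bimodule functor via $\sigma$. Hence so is its right adjoint
$$F(M)=\bigoplus_g\operatorname{Hom}(P\otimes\delta_g,M)\otimes\delta_g.$$
The functor $F$ is exact and faithful, and $e$ identifies $F|_{\mathcal C_0}$ with the identity.

Bimodule endofunctors of $\mathcal C_0$ are the same as objects of $\mathcal V$. So the monad of the adjunction is $R\otimes-$ for an algebra $R=F(P)$ in $\mathcal V$. By Beck's theorem, $F$ identifies $\mathcal C$ with the category of $R$-modules in $\mathcal C_0$. On objects of $\mathcal C_0$, the algebra $R$ acts through $\varepsilon=F(e)$.

**Step 4: the coproduct and associator.** Define $\tau:FM\otimes FN\to F(M\otimes N)$ as the adjoint of
$$P\otimes FM\otimes FN\xrightarrow{d}P\otimes P\otimes FM\otimes FN\xrightarrow{\sigma}P\otimes FM\otimes P\otimes FN\to M\otimes N.$$
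If $M$ or $N$ lies in $\mathcal C_0$, counitality of $d$ shows that $\tau$ is the bimodule constraint of $F$. By exactness and induction on length, $\tau$ is always an isomorphism.

It is also compatible with inserting an object of $\mathcal C_0$ to the left of $M$, between $M$ and $N$, or to the right of $N$. The first follows from the invariance of $d$, the second from multiplicativity of $\sigma$, and the third from the definition.

For $X\in\mathcal V$, consider natural morphisms
$$X\otimes FM_1\otimes\dots\otimes FM_n\to FM_1\otimes\dots\otimes FM_n$$
compatible with such insertions in all $n+1$ positions. At the leftmost position we use the half-braiding of $X$. Each such family is the action of a unique morphism $X\to R^{\otimes n}$ in $\mathcal V$. Indeed, evaluate the family at $M_i=P$ and compose with the units $\mathbf 1\to R$. Naturality for the counits $P\otimes FM_i\to M_i$, together with the last $n$ compatibilities, recovers the family from this morphism. The leftmost compatibility says that the morphism lies in $\mathcal V$.

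Apply this, through $\tau$, to the action of $R$ on $F(M\otimes N)$ and to the associator of $\mathcal C$. We obtain $\Delta$ and $\Phi$. By uniqueness, the module axioms and the monoidal category axioms give the quasi-bialgebra axioms. Thus $\mathcal C\simeq{}_R\mathcal C_0$ as monoidal categories.

**Step 5: the filtration.** The simple modules are the $\delta_g$, and $I$ acts on them by zero. So $I$ is nilpotent and $I^n=F(\operatorname{rad}^nP)$.

The counit axioms give $\Delta(I)\subseteq I\otimes R+R\otimes I$, and $\Phi\equiv1$ modulo terms of positive filtration degree. Therefore $\operatorname{gr}R$ is a connected graded bialgebra generated by $V$.

Finally, $V=\operatorname{rad}P/\operatorname{rad}^2P$, with the half-braiding induced by $\sigma$. This gives its support. Its independence of choices follows from Step 1. ∎

## 4. Removing the higher terms

Let $B$ be a finite-dimensional Hopf algebra in a semisimple braided category. Put
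$$C^{r,s}(B)=\operatorname{Hom}(B^{\otimes r},B^{\otimes s}),\qquad r,s\ge0.$$
Let $\partial_h$ be the Hochschild differential for the diagonal bimodule $B^{\otimes s}$. Let $\partial_c$ be the dual differential for the codiagonal bicomodule $B^{\otimes r}$. They commute. The *full Gerstenhaber–Schack complex* $C(B)$ is the total complex, with differential $D=\partial_h+(-1)^r\partial_c$; see [AKM, §2].

If $B$ is graded, then $C(B)$ is the direct sum of the subcomplexes of maps raising degree by $\ell$. The normalized cochains, which vanish when a unit or counit is applied in any position, compute the same cohomology.

The next proof follows the order-by-order method of Drinfeld, also used in [EG1].

**Proposition 4.1.** *Let $R$ be as in Proposition 3.1 and $B=\operatorname{gr}R$. If $H^3(C(B))=0$, then a twist of $R$ is isomorphic to $B$ with trivial associator.*

*Proof.* Since $\mathcal V$ is semisimple, we can split the filtration and identify $R$ with $B$ as an object, preserving the unit and counit. Write
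$$m_R=m+\sum_{\ell>0}m_\ell,\qquad\Delta_R=\Delta+\sum_{\ell>0}\Delta_\ell,\qquad\Phi=1+\sum_{\ell>0}\phi_\ell,$$
where a term with subscript $\ell$ raises degree by $\ell$. These terms are normalized.

Take the least $\ell$ with $(m_\ell,\Delta_\ell,\phi_\ell)\neq0$. The degree $\ell$ parts of associativity, multiplicativity of $\Delta_R$, quasi-coassociativity and the pentagon are, respectively,
$$\partial_hm_\ell=0,\qquad\partial_cm_\ell+\partial_h\Delta_\ell=0,\qquad\partial_c\Delta_\ell+\partial_h\phi_\ell=0,\qquad\partial_c\phi_\ell=0.$$
So $z=(m_\ell,\Delta_\ell,-\phi_\ell)\in C^{2,1}\oplus C^{1,2}\oplus C^{0,3}$ is a cocycle.

No nonzero element of $C^{2,0}$ raises degree. Hence there are normalized $f\in C^{1,1}$ and $j\in C^{0,2}$ of degree $\ell$ with
$$z=D(f,j)=(\partial_hf,\ \partial_hj-\partial_cf,\ \partial_cj).$$
Transport the structure of $R$ along $\mathrm{id}+f$, and then twist by $1+j$. The terms of degree less than $\ell$ are unchanged. Those of degree $\ell$ become
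$$m_\ell-\partial_hf=0,\qquad\Delta_\ell+\partial_cf-\partial_hj=0,\qquad\phi_\ell+\partial_cj=0.$$
The grading of $B$ is bounded, so the process stops after finitely many steps. ∎

## 5. Proof of Theorem B

In Sections 5.1–5.3, $\mathfrak B_q$ is finite-dimensional over $k$. Thus each $q_{ii}$ has finite order $N_i\ge2$. Put
$$\operatorname{Rad}Q=\{\alpha\in\Lambda:\ Q(\alpha)=1,\ b(\alpha,\mu)=1\text{ for all }\mu\in\Lambda\}.$$

### 5.1. Passing to the double

For $\alpha\in\operatorname{Rad}Q$, the object $k_\alpha$ has trivial double braiding with every object. So we can form the complex
$$C^{r,s}(\mathfrak B_q,\alpha)=\operatorname{Hom}_{\mathrm{Vec}_\Lambda^q}(\mathfrak B_q^{\otimes r},\mathfrak B_q^{\otimes s}\otimes k_\alpha).$$
Its differentials are those of Section 4, with $k_\alpha$ moved to the right by the braiding.

Let $\mathcal O_q$ be the category of finite-dimensional $\Lambda$-graded $U(q)$-modules in which $K_i$ and $L_i$ act in degree $\mu$ by $q(\alpha_i,\mu)$ and $q(\mu,\alpha_i)^{-1}$.

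This is the usual description, via the double, of Yetter–Drinfeld modules over $\mathfrak B_q$ in $\mathrm{Vec}_\Lambda^q$. Explicitly, write the coaction as $v\mapsto1\otimes v+\sum_jx_j\otimes y_jv+\cdots$. On degree $\mu$, the Yetter–Drinfeld condition reads
$$y_jx_i-q_{ij}x_iy_j=\delta_{ij}(1-b(\alpha_i,\mu)),$$
and one takes $E_i=x_i$ and $F_i=L_iy_i$. For $\alpha\in\operatorname{Rad}Q$, the space $k_\alpha$ is an object of $\mathcal O_q$ with $E_i=F_i=0$.

**Lemma 5.1.** *For $\alpha\in\operatorname{Rad}Q$, we have $H^n(C(\mathfrak B_q,\alpha))\cong\operatorname{Ext}^n_{\mathcal O_q}(k_0,k_\alpha)$.*

*Proof.* This is the braided form of an argument known for ordinary Hopf algebras [Ta]. Write $B=\mathfrak B_q$, and let $\mathcal T$ be the category of Hopf bimodules over $B$ in $\mathrm{Vec}_\Lambda^q$. By [BD], taking coinvariants is an equivalence from $\mathcal T$ to Yetter–Drinfeld modules. It takes $B$ to $k_0$ and $B\otimes k_\alpha$ to $k_\alpha$.

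The bar resolution of $B$ in $\mathcal T$ has terms $P_r=B\otimes B^{\otimes r}\otimes B$, with outer actions and codiagonal coactions. The cobar resolution of $B\otimes k_\alpha$ has terms $J^s=B\otimes(B^{\otimes s}\otimes k_\alpha)\otimes B$, with diagonal actions and outer coactions.

The exact functor $M\mapsto B\otimes M\otimes B$ used here is right adjoint to the exact forgetful functor from $\mathcal T$ to bimodules. Hence
$$\operatorname{Ext}^n_{\mathcal T}(P_r,J^s)=\operatorname{Ext}^n_{\rm bimod}(P_r,B^{\otimes s}\otimes k_\alpha).$$
Since $P_r$ is a free bimodule, this is zero for $n>0$, and it is $C^{r,s}(B,\alpha)$ for $n=0$. The bar and cobar differentials induce $\partial_h$ and $\partial_c$. So the total complex computes $\operatorname{Ext}_{\mathcal T}(B,B\otimes k_\alpha)$. ∎

### 5.2. The possible weights

Let $T_n\subseteq\mathbb N^\theta$ be the set of degrees occurring in $\operatorname{Tor}_n^{\mathfrak B_q}(k,k)$. Then $T_0=\{0\}$ and $T_1=\{\alpha_1,\dots,\alpha_\theta\}$. The set $T_2$ consists of the degrees of a minimal set of homogeneous relations. Elements of $T_n$ have coordinate sum at least $n$. Put
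$$S(q)=\pm T_3\ \cup\ \pm\{\rho-\alpha_t:\rho\in T_2,\ 1\le t\le\theta\}.$$

**Lemma 5.2.** *If $\operatorname{Ext}^3_{\mathcal O_q}(k_0,k_\alpha)\ne0$, then $\alpha\in S(q)$.*

*Proof.* Objects of $\mathcal O_q$ are modules over the algebra $\dot U=\bigoplus_\mu U^-U^+1_\mu$, where $1_\mu$ is the projection onto degree $\mu$. Use the bar resolution relative to the semisimple subalgebra $Z=\bigoplus_\mu k1_\mu$. It shows that $\operatorname{Ext}^n(k_0,k_\alpha)$ is dual to the homology of a complex with finite-dimensional terms $1_\alpha\dot U^{\otimes_Zn}1_0$.

Filter $\dot U$ by the number of letters $E_i,F_i$. In the associated graded algebra, the $E_i$ commute with the $F_j$. By the triangular decomposition, the associated graded complex is the degree $\alpha$ part of the bar complex of the ordinary tensor product algebra $U^-\otimes U^+$.

So $\operatorname{Tor}_3^{U^-\otimes U^+}(k,k)_\alpha\ne0$. By the Künneth formula, $\alpha=\mu-\nu$ with $\mu\in T_r$ and $\nu\in T_{3-r}$ for some $r$. ∎

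**Lemma 5.3.** *If $\alpha\in\operatorname{Rad}Q$ has both a positive and a negative coordinate, then $\alpha\notin S(q)$.*

*Proof.* Clearly $\alpha\notin\pm T_3$. After changing sign, suppose that $\alpha=\rho-\alpha_t$ with $\rho\in T_2$. The negative coordinate of $\alpha$ must equal $-1$. So $\alpha$ extends to a basis $e_1=\alpha,e_2,\dots,e_\theta$ of $\Lambda$.

Define a bicharacter $\tilde q$ by
$$\tilde q(e_i,e_i)=Q(e_i),\qquad\tilde q(e_i,e_j)=b(e_i,e_j),\quad\tilde q(e_j,e_i)=1\quad(i<j).$$
It has the same quadratic form as $q$. Hence $\mathfrak B_{\tilde q}$ is a twist of $\mathfrak B_q$ by a $2$-cocycle on $\Lambda$, and it has the same dimension and the same set $T_2$.

Also $\tilde q(\alpha,-)=\tilde q(-,\alpha)=1$. So we can realize $\mathfrak B_{\tilde q}$ over the group $\Lambda/\mathbb Z\alpha$, with $g_i=\alpha_i$ and $\chi_i=\tilde q(-,\alpha_i)$. Every homogeneous generating set of the defining ideal contains an element of degree $\rho=\alpha_t+\alpha$. That element has the same group degree and character as $x_t$. This contradicts (F4). ∎

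**Lemma 5.4.** *If $\alpha=n\alpha_i\in\operatorname{Rad}Q$ with $n\in\mathbb Z$, then $\alpha\notin S(q)$.*

*Proof.* We may assume $n\ge0$. Put $\xi=q_{ii}$ and $N=N_i$, and suppose $\alpha\in S(q)$. Considering coordinate sums, we get $n\geq1$, and either $\alpha\in T_3$ or $\alpha+\alpha_t\in T_2$ for some $t$.

In degrees lying in $\mathbb N\alpha_i$, the bar complex of $\mathfrak B_q$ is that of $k[x_i]/(x_i^N)$. For this algebra, $\operatorname{Tor}_2$ lies in degree $N$ and $\operatorname{Tor}_3$ in degree $N+1$. So if $\alpha\in T_3$ or $t=i$, then $n=N\pm1$. This gives $Q(\alpha)=\xi^{n^2}=\xi\neq1$, a contradiction.

Now let $n\alpha_i+\alpha_t\in T_2$ with $t\ne i$. Put $m=m_{it}$ and $z_h=(\operatorname{ad}_cx_i)^hx_t$. In the free algebra on $x_i,x_t$, the elements $z_hx_i^l$ span the part of degree one in $x_t$. By (F2), the relations of degree at most one in $x_t$ are therefore generated by $x_i^N$ and $z_{m+1}$.

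We have $m+1\le N$. By the quantum binomial formula, $z_N$ lies in the ideal generated by $x_i^N$. So minimality of the relation forces $n=m+1<N$. The definition of $m$ then gives $b(\alpha_i,\alpha_t)=\xi^{1-n}$. Hence
$$1=b(\alpha,\alpha_t)=\xi^{n-n^2}=\xi^nQ(\alpha)^{-1}=\xi^n.$$
This contradicts $0<n<N$. ∎

### 5.3. Changing the positive system

Lemmas 5.3 and 5.4 say nothing about a general positive weight, which is where a nontrivial associator would lie. However, the Ext groups are invariant under reflections, and a reflection can change the signs of the coordinates.

**Theorem 5.5.** *$\operatorname{Ext}^3_{\mathcal O_q}(k_0,k_\alpha)=0$ for every $\alpha\in\operatorname{Rad}Q$.*

*Proof.* Let $q'$ be the reflection of $q$ at $i$. The isomorphism in (F5), together with regrading by $s_i$, gives an equivalence $\mathcal O_q\simeq\mathcal O_{q'}$. It sends $k_0$ to $k_0$ and $k_\alpha$ to $k_{s_i\alpha}$, and $s_i\alpha\in\operatorname{Rad}Q'$.

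Suppose the Ext group is nonzero. By Lemma 5.2,
$$w\alpha\in S(q'')\cap\operatorname{Rad}Q''$$
for every composite $w$ of successive reflections, where $q''$ is the resulting bicharacter. By Lemmas 5.3 and 5.4, each $w\alpha$ has at least two nonzero coordinates, and all its nonzero coordinates have the same sign.

A reflection changes only one coordinate, so it cannot change this common sign. But by (F2), some $w$ maps $\mathbb N^\theta$ into $-\mathbb N^\theta$, and so reverses the sign. This is a contradiction. ∎

### 5.4. Conclusion

Let $V$ be as in Theorem B. Put $B=\mathfrak B(V)$ and $K=\langle\operatorname{supp}V\rangle$, an abelian normal subgroup of $G$. Restriction of half-braidings is an exact faithful braided functor from the objects of $\mathcal V$ supported in $K$ to $\mathcal V'=\mathcal Z(\mathrm{Vec}_K^\omega)$. Let $B'$ be the image of $B$.

The conjugation action of $G$ on morphisms, from Step 2 of Proposition 3.1, respects composition and tensor products. Morphisms in $\mathcal V$ are the $G$-invariant ones, and morphisms in $\mathcal V'$ are the $K$-invariant ones. So $C(B)=C(B')^{G/K}$ is a direct summand of $C(B')$.

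By (F1), $\mathcal V'$ is pointed. Let $A$ be its group of simple objects, and write $V=a_1\oplus\dots\oplus a_\theta$ in $\mathcal V'$. Define $\pi:\Lambda\to A$ by $\pi(\alpha_i)=a_i$. Choose a bicharacter $q$ on $\Lambda$ with $q(\mu,\mu)=Q(\pi\mu)$.

Abelian $3$-cocycles are classified by their quadratic forms (Eilenberg–Mac Lane; see [JS]). Hence $\pi$ lifts to an exact faithful braided tensor functor $\mathrm{Vec}_\Lambda^q\to\mathcal V'$. It preserves quantum symmetrizers, so it takes $\mathfrak B_q$ to $B'$. In particular, $\mathfrak B_q$ is finite-dimensional.

For each $\alpha\in\ker\pi$, choose an isomorphism $\pi(k_\alpha)\cong\mathbf 1$. Decomposing morphisms by $\Lambda$-degree gives
$$C(B')\cong\bigoplus_{\alpha\in\ker\pi}C(\mathfrak B_q,\alpha).$$
The differentials agree by naturality of the braiding. Since $\ker\pi\subseteq\operatorname{Rad}Q$, Lemma 5.1 and Theorem 5.5 give $H^3(C(B'))=0$. This proves Theorem B. ∎

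The same functor, together with (F1) and (F3), shows:

$(*)$ *$V$ is admissible if and only if $\operatorname{supp}V$ is commutative and $\dim\mathfrak B(V)<\infty$.*

## 6. Proof of Theorem C

We use reduction modulo $p$, followed by degeneration along a normal $p$-subgroup. This idea is due to Heckenberger, Meir and Vendramin [HMV] and is also used in [AHV]. Here the reduction has the added effect of removing the $p$-part of $\omega$.

Let $G$ and $V$ be as in Theorem C, and put $X=\operatorname{supp}V$. For a subgroup $H$, the part of $V$ supported on a union of conjugacy classes of $H$ is an object of $\mathcal Z(\mathrm{Vec}_H^\omega)$. Its Nichols algebra is finite-dimensional, since its quantum symmetrizers are restrictions of those of $V$. Throughout, $p$ is an odd prime and $\mathbb F=\overline{\mathbb F}_p$.

**Lemma 6.1.** *Let $H$ have odd order and a normal Sylow $p$-subgroup $S$, with $H/S$ abelian and generated by two elements. Let $W\in\mathcal Z(\mathrm{Vec}_H^\omega)$ have finite-dimensional Nichols algebra. Then there exist:*

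- *a central extension $\tilde H\to H$, with kernel of odd order prime to $p$;*
- *an ordinary Yetter–Drinfeld module $\tilde W$ over $\mathbb F\tilde H$, with finite-dimensional Nichols algebra, whose support maps bijectively onto $\operatorname{supp}W$.*

*Proof.* Take $\omega$ with values in roots of unity. The twisted double of $H$ is semisimple and defined over a cyclotomic field, so $W$ is defined over a number field. Localize its ring of integers at a prime above $p$. The $H$-translates of a homogeneous basis of $W$ span a graded lattice stable under the projective action.

Reduction gives an object $\bar W$ over $\mathbb F$ for the reduced cocycle $\bar\omega$, with the same support. The quantum symmetrizers of $W$ vanish in high degree, hence so do those of $\bar W$.

The group $\mathbb F^\times$ is uniquely $p$-divisible, so the class of $\bar\omega$ is inflated from $H/S$. Let $e$ be the exponent of $H/S$, and choose surjections
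$$E=(\mathbb Z/e^2)^2\to(\mathbb Z/e)^2\to H/S.$$
By the Künneth formula, $H^3((\mathbb Z/e)^2,\mathbb F^\times)\cong H^4((\mathbb Z/e)^2,\mathbb Z)$ is generated by products of two classes of degree $2$. Each such class pulls back to a multiple of $e$ in $H^2(E,\mathbb Z)$, a group of exponent $e^2$. So the products pull back to zero. Therefore $\bar\omega$ becomes a coboundary on $\tilde H=H\times_{H/S}E$.

Choose a set-theoretic section $s:H/S\to E$. Put $\bar W_h$ in degree $(h,s(hS))$, and let $\tilde H$ act through $H$. Since $E$ is abelian, this is a Yetter–Drinfeld module for the pulled-back cocycle. The braid group actions on its tensor powers are unchanged. Trivializing the cocycle gives $\tilde W$. ∎

Write a Dynkin diagram of rank two as $(q_{11},\,q_{12}q_{21},\,q_{22})$.

**Lemma 6.2.** *Let $t,\lambda\in\mathbb F^\times$ have odd order, with $t\ne1$. If the diagram $(1,t,\lambda)$ has finite-dimensional Nichols algebra, then $p=3$ and $t\lambda=1$.*

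*Proof.* In every iterated reflection, all labels have odd order and the edge label is not $1$. For $\xi$ of odd order, $(2)_\xi$ and $(4)_\xi$ are nonzero. A reflection at a vertex $i$ with $q_{ii}^{m_{ij}}q_{12}q_{21}=1$ does not change the diagram.

By (F2), after reflections and renumbering, $m_{21}=1$ and $m_{12}\le3$. The diagram is then $(\zeta,r^{-1},r)$ with $r\neq1$. If $\zeta^{m_{12}}=r$, both reflections preserve the diagram and no vertex has label $1$. This is impossible. So $m_{12}=2$ and $(3)_\zeta=0$.

Reflection at the second vertex preserves this diagram. Reflection at the first gives a diagram of the same form with $r$ replaced by $\zeta r^{-1}$, again with $m_{12}=2$. So the original diagram has this form, up to numbering. Since $r\ne1$, its vertex labelled $1$ is the vertex labelled $\zeta$. Hence $3=(3)_\zeta=0$ in $\mathbb F$, and $t\lambda=1$. ∎

**Lemma 6.3.** *If $x\in X$ normalizes a $p$-subgroup $P\le G$, then the $p'$-part of $x$ centralizes $P$.*

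*Proof.* Suppose not. By Burnside's theorem on coprime automorphisms, $x$ has an eigenvalue $t\ne1$ on $M=(P/\operatorname{Frat}P)\otimes\mathbb F$, where $\operatorname{Frat}$ denotes the Frattini subgroup.

Apply Lemma 6.1 to $H=P\langle x\rangle$ and the part of $V$ supported on the $H$-class of $x$. In that construction $P$ lifts to a normal subgroup of $\tilde H$ with abelian quotient. So the support of $\tilde W$ maps to a single element $g\in\tilde H/P$.

Let $\mathcal H=\mathfrak B(\tilde W)\#\mathbb F\tilde H$. Let $\mathfrak a$ be the Hopf ideal generated by the elements $u-1$, for $u\in P$. Then $\mathcal H'=\bigoplus_n\mathfrak a^n/\mathfrak a^{n+1}$ is a finite-dimensional Hopf algebra, graded both by $n$ and by the Nichols degree.

The part of $\mathcal H/\mathfrak a$ of Nichols degree one is $\tilde W_P\otimes\mathbb F[\tilde H/P]$. The space of coinvariants $\tilde W_P$ is nonzero, because $P$ is a $p$-group and $\mathbb F$ has characteristic $p$. Choose an eigenvector $v\in\tilde W_P$ of $g$. Then
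$$\Delta v=v\otimes1+g\otimes v,\qquad gvg^{-1}=\lambda v.$$

Since $\mathcal H$ retracts onto $\mathbb F\tilde H$, the classes of the elements $u-1$ span a copy of $M$ in $\mathfrak a/\mathfrak a^2$. They are primitive in $\mathcal H'$. Choose a nonzero $y\in M$ with $gyg^{-1}=ty$.

The elements $g,y,v$ generate a finite-dimensional pointed Hopf algebra. By their bidegrees, $y$ and $v$ are linearly independent modulo its coradical $\mathbb F\langle g\rangle$. Passing to the coradical grading shows that the Nichols algebra with diagram $(1,t,\lambda)$ is finite-dimensional. By Lemma 6.2, $p=3$ and $t=\lambda^{-1}$.

This holds for every eigenvalue $t\ne1$ of $x$ on $M$, with the same $\lambda$. The action on $M$ is defined over $\mathbb F_3$, so $t^3$ is also such an eigenvalue. Hence $t^3=t$. This is impossible, because $t\neq1$ has odd order. ∎

**Lemma 6.4.** *A nilpotent subgroup of $G$ generated by elements of $X$ is abelian.*

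This also follows from the recent rank two classification of Li [Li]. We give an independent proof.

*Proof.* Let $H$ be a minimal counterexample. Then $H=\langle x,y\rangle$ with $x,y\in X$. In a noncyclic nilpotent group, the normal closure of one element is a proper subgroup. By minimality, the normal closures of $x$ and $y$ are abelian. The commutator $z=[y,x]$ lies in both, so it is central. Let $n\geq3$ be its order. The classes of $x$ and $y$ are $x\langle z\rangle$ and $y\langle z\rangle$.

Put $K=\langle x,z\rangle$. By (F1), $\mathcal Z(\mathrm{Vec}_K^\omega)$ is pointed. Its group of simple objects is an extension
$$0\to\widehat K\to A\to K\to0.$$
So $|A|$ is odd, and the values of $Q$ have odd order.

Conjugation by $\delta_y$ induces an automorphism $\varphi$ of $(A,Q)$ of odd order. We have $(\varphi-1)^2=0$ on both $K$ and $\widehat K$, so $(\varphi-1)^4=0$ on $A$.

Let $a\in A$ be a summand of $V_x$. Each $\varphi^ja$ is a summand of the part of $V$ supported in $K$. The elements $a,\varphi a,\dots,\varphi^{n-1}a$ have distinct degrees in $K$.

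If $\varphi^ja\ne a$, then $b(a,\varphi^ja)=1$. Otherwise the orbit of $a$ under $\varphi^j$, which has odd length at least $3$, would form a cycle in the Dynkin diagram with no label $-1$. That would contradict (F3).

Suppose $n\ge5$. Pair $a$ with both sides of
$$a=4\varphi a-6\varphi^2a+4\varphi^3a-\varphi^4a.$$
This gives $Q(a)^2=b(a,a)=1$. So $Q(a)=1$, again contradicting (F3).

Thus $n=3$, and $H$ is the product of a $3$-group and an abelian group generated by two elements. Apply Lemma 6.1 with $p=3$, and restrict to the subgroup generated by the lifts of $x$ and $y$ in the support. Choose simple Yetter–Drinfeld submodules supported on the classes of these two lifts. Both supports have size $3$. The lifts do not commute, so the double braiding is nontrivial. This contradicts (F6). ∎

*Proof of Theorem C.* By the Feit–Thompson theorem, $G$ is solvable. Let $F=\prod_pO_p(G)$ be its Fitting subgroup. Let $x\in X$, with $p$-parts $x_p$.

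By Lemma 6.3, $F\langle x\rangle$ is the product of the pairwise commuting $p$-groups $O_p(G)\langle x_p\rangle$. So it is nilpotent. By Lemma 6.4, $x$ commutes with all its $F$-conjugates. Hence $[[u,x],x]=1$ for all $u\in F$.

By Gaschütz's theorem, $F/\operatorname{Frat}G$ is a direct sum of irreducible $G$-modules over prime fields. Since $G$ is solvable, its centralizer in $G$ is $F$. On each summand we have $(x-1)^2=0$.

On a summand of characteristic $p$, the image of $G$ has odd order and no nontrivial normal $p$-subgroup. Such a group is $p$-stable [Go, §3.8]: in a faithful representation in characteristic $p$, no element has minimal polynomial $(T-1)^2$. So $x$ acts trivially on every summand, and $x\in F$.

Therefore $\langle X\rangle\subseteq F$ is nilpotent. By Lemma 6.4 it is abelian. ∎

## 7. Proof of Theorem A and consequences

*Proof of Theorem A.* Take $R$ and $V$ from Proposition 3.1. The algebra $\mathfrak B(V)$ is a quotient of $\operatorname{gr}R$, so it is finite-dimensional. Under each of the three hypotheses $\operatorname{supp}V$ is commutative; in the odd case this is Theorem C. So $V$ is admissible by $(*)$.

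Restricting to $K=\langle\operatorname{supp}V\rangle$ and applying (F1) gives $\operatorname{gr}R=\mathfrak B(V)$. By Theorem B and Proposition 4.1, a twist of $R$ is isomorphic to $\mathfrak B(V)$. Hence $\mathcal C\simeq\mathcal C(G,\omega,V)$.

Conversely, by $(*)$ every admissible $V$ defines a pointed finite tensor category $\mathcal C(G,\omega,V)$. Its projective cover of $\mathbf 1$ is $\mathfrak B(V)$, and the half-braiding of $\mathfrak B(V)$ is a valid choice in Step 1 of Proposition 3.1. So that proposition recovers $V$.

A tensor equivalence between two such categories preserves semisimple objects and the construction in Step 1. It therefore takes $V$ to $V'$. In the other direction, an equivalence of the semisimple parts taking $V$ to $V'$ identifies the Nichols algebras, and hence their module categories. ∎

**Corollary 7.1.** *Let $H$ be a finite-dimensional basic quasi-Hopf algebra whose group of characters is abelian or has odd order. Then $H$ is twist equivalent to $\operatorname{gr}H$. Dually, every finite-dimensional pointed coquasi-Hopf algebra over such a group is gauge equivalent to its associated coradically graded algebra.*

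*Proof.* By Theorem A, $\operatorname{Rep}H\simeq\operatorname{Rep}H'$ with $H'$ radically graded. A finite-dimensional quasi-Hopf algebra is determined up to twist by its tensor category [EGNO, §§5.13, 6.1]. So $H\cong(H')^J$ for some twist $J$. Then $\operatorname{gr}H\cong(H')^{J_0}$, where $J_0$ is the degree zero part of $J$. ∎

**Corollary 7.2.** *Consider the categories satisfying the hypotheses of Theorem A.*

1. *There are only finitely many of each Frobenius–Perron dimension, up to tensor equivalence.*
2. *They satisfy the Etingof–Ostrik finite generation conjecture: $\operatorname{Ext}^*(\mathbf 1,\mathbf 1)$ is a finitely generated algebra, and each $\operatorname{Ext}^*(\mathbf 1,M)$ is a finitely generated module over it.*
3. *If $G$ is abelian and $\mathcal Z(\mathrm{Vec}_G^\omega)$ is pointed, then $\mathcal C$ is a de-equivariantization of the comodule category of a finite-dimensional pointed Hopf algebra over an abelian group. This applies to cyclic $G$ of every order.*

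*Proof.* (1) The dimension $|G|\dim\mathfrak B(V)$ bounds $|G|$ and $\dim V$. The group $H^3(G,k^\times)$ is finite, and $\mathcal Z(\mathrm{Vec}_G^\omega)$ is a fusion category.

(2) Put $K=\langle\operatorname{supp}V\rangle$. The objects with composition factors in $K$ form a tensor subcategory. It is a direct summand of $\mathcal C$, because simple objects in different cosets of $K$ have no extensions. So we may assume that $G=K$ is abelian. By Theorem A, $\mathcal C$ is coradically graded, and that case is the main theorem of Li and Liu [LL].

(3) For coradically graded categories this is [AG, Theorem 1.1]. Theorem A removes the grading hypothesis. ∎

**Example.** Let $G=\mathbb Z/2$. For trivial $\omega$, the four simple objects of the center have $Q=1,1,1,-1$. The admissible objects are the multiples of the last one, and they give the Nichols Hopf algebras $H_{2^n}$.

For nontrivial $\omega$, the values are $Q=1,1,i,-i$. The admissible objects are $0$, $a_+$, $a_-$ and $a_+\oplus a_-$, where $Q(a_\pm)=\pm i$. They give the quasi-Hopf algebras $H(2)$, $H_\pm(8)$ and $H(32)$ of [EG1].
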